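# Distortion of Cremona transformations in every dimension

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The Cremona group $Cr_d(\mathbb C)$ consists of the birational automorphisms of $\mathbb P^d$. One test of how far it is from being linear is the distortion of its elements. Let $\Gamma$ be a finitely generated group, with word length $|\cdot|$, and let $f\in\Gamma$ have infinite order. The *distortion* of $f$ is the function
$$r\mapsto\max\{n:\ |f^n|\le r\}.$$
In a linear group it is at most exponential. Cantat and Cornulier [CC1] determined it for $Cr_2(\mathbb C)$ and found that it can be doubly exponential, but no worse. Their method leaves open what happens when $d\ge3$.

We show that nothing worse happens in any dimension. Fix a complex projective variety $X$, a finitely generated subgroup $\Gamma$ of $\operatorname{Bir}(X)$ and an element $f\in\Gamma$ of infinite order.

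**Theorem 1.1** (= Theorem 7.2). *There is $c>0$ such that, for all $n\ge3$,*

1. $|f^n|\ge c\log\log n$;
2. $|f^n|\ge c\log n$, *unless some positive power of $f$ lies in an algebraic subgroup of $\operatorname{Bir}(X)$ isomorphic to $\mathbb G_a$.*

Both bounds are sharp. The first is attained by a translation of the plane [CC1]. The second is attained by the monomial map $(x,y,z)\mapsto(x,xy,z)$ in $SL_3(\mathbb Z)\subset Cr_3(\mathbb C)$. Since $\Gamma$ is finitely generated, the first bound holds over every field of characteristic zero.

The theorem excludes some well-known groups from all Cremona groups at once. Higman's group is
$$\langle a_i,\ i\in\mathbb Z/4\mid a_{i+1}a_ia_{i+1}^{-1}=a_i^2\rangle ,$$
and the Baumslag–Gersten group is $\langle a,t\mid (tat^{-1})a(tat^{-1})^{-1}=a^2\rangle$.

**Corollary 1.2** (= Corollary 7.3). *Every homomorphism from Higman's group to $\operatorname{Bir}(X)$ is trivial. Every homomorphism from the Baumslag–Gersten group to $\operatorname{Bir}(X)$ has cyclic image.*

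When the iterates of $f$ have bounded degree we use heights, following [CC1]. Otherwise we need a lower bound for the degree of each individual iterate, which is Theorem 6.3. The constants are not effective, and positive characteristic is not treated.

## 2. Background: word length and degree growth

A word of length $r$ has degree at most $C^r$, so lower bounds for $\deg f^n$ give upper bounds for distortion. In dimension two the necessary bounds come from the classification of Gizatullin and Diller–Favre [DF].

In higher dimension, Urech [U] bounded the number of iterates of small degree of a polynomial automorphism. Cantat and Xie [CX] gave a universal, very slowly growing, lower bound for $\max_{m\le n}\deg f^m$. Bounds of these kinds do not control distortion, because they allow $f^n$ to have very small degree for a sparse set of very large $n$.

Counting contracted hypersurfaces does give a bound for every $n$ [CC2], [LU]. However, it says nothing about maps that are regular on an invariant open set. In the opposite direction, Hu [H] has shown that subexponential degree growth is polynomially bounded.

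Our argument is a form of the Noether–Fano method. We average the pull-backs of an ample divisor to get an almost invariant divisor $M$. When $f$ preserves no fibration, the adjoint divisor $K+\tau M$, at its pseudo-effective threshold, is almost trivial. Birkar's boundedness theorems then limit the number of times that the negative part of $K+tM$ can change its support for $t$ near $\tau$. This turns almost invariance into invariance.

The induction along Fano fibrations in Section 4 is modelled on the treatment of exactly trivial adjoint divisors by Birkar, Di Cerbo and Svaldi [BDS] and by Birkar [B3].

## 3. Degrees and negative parts

This section fixes notation and states the results that we quote. Models are projective, boundaries are effective $\mathbb Q$-divisors, and *$\delta$-lc* means that all log discrepancies are at least $\delta$. A *fibration* is a dominant rational map with irreducible general fibre. A subscript denotes the push-forward of a divisor to a model.

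**Degrees.** Let $H$ be ample on a smooth model $X$ of dimension $d$, and put $\deg f=f^*H\cdot H^{d-1}$. For a rational function $\varphi$, let $\deg\varphi$ be the degree of its polar divisor. Siu's inequality says that
$$d\,\frac{D\cdot H^{d-1}}{H^d}\,H-D$$
is pseudo-effective whenever $D$ is nef on a higher model. It has the following standard consequences (see [D]).

- Up to a bounded factor, degrees do not depend on $(X,H)$.
- $\deg fg\le C\deg f\deg g$ and $\deg f^{-1}\le C(\deg f)^{d-1}$.
- If $\varphi_1,\dots,\varphi_m$ generate $\mathbb C(X)$, then $\deg f\asymp\sum\deg(\varphi_j\circ f)$.
- On a subfield $\mathbb C(Y)\subset\mathbb C(X)$, the degrees of functions computed on $X$ and on $Y$ are comparable.

If $\deg f^n$ is bounded then, by Weil's theorem ([W]; see [C, §2]), $f$ is an automorphism of some smooth model, and a power of it lies in $\operatorname{Aut}^0$.

**Negative parts.** For a pseudo-effective divisor $D$ on a smooth variety, let $N(D)=\sum\nu_E(D)E$ be the negative part of its divisorial Zariski decomposition [N, III.1]. Each $\nu_E$ is subadditive and vanishes on the closed movable cone of divisors. The components $B_j$ of $N(D)$ are numerically independent, and $N(B)=B$ for every effective $B$ supported on them.

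**Lemma 3.1.** *No non-zero combination $\sum a_jB_j$ lies in the closed movable cone.*

*Proof.* Write it as $B^+-B^-$, with $B^\pm$ effective and without common component. If it lies in that cone then $B^+=N(B^+)\le B^-$, so $B^+=0$. Then $-B^-$ is pseudo-effective, so $B^-=0$. ∎

**Curves.** A curve class is *movable* if it is non-negative on pseudo-effective divisors. We identify such a class $\alpha$ with its numerical pull-backs to higher smooth models. Then $K\cdot\alpha$ does not depend on the model, and $g_*\alpha$ is defined for each fibration $g$.

**Quoted theorems.**

**(M)** [BCHM]. Let $(W,\Delta)$ be $\mathbb Q$-factorial and klt over $T$, with $\Delta$ big and $K+\Delta$ pseudo-effective over $T$. Then it has a good $\mathbb Q$-factorial minimal model over $T$. Passing to this model contracts the divisors in the relative stable base locus and does not decrease log discrepancies. A positive pseudo-effective threshold of $K+s\Delta$ is rational. Any finite set of exceptional divisors of log discrepancy at most $1$ over a klt pair can be extracted on a $\mathbb Q$-factorial model.

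**(P)** [BP]. Let $W\to T$ be a fibration that is a morphism of smooth varieties, and let $(W,\Theta)$ be klt. If $K_W+\Theta$ is pseudo-effective on the very general fibre, then $K_{W/T}+\Theta$ is pseudo-effective.

**(B1)** [B1, Theorem 1.8]. Let $(V,B)$ be $\delta$-lc of dimension $d$, with $A$ very ample and $A^d\le r$. Let $G\ge0$ be $\mathbb Q$-Cartier, and let $A-B$ and $A-G$ be pseudo-effective. Then $(V,B+tG)$ is lc for some $t=t(d,r,\delta)>0$.

**(B2)** [B2, Theorems 1.2 and 1.3]. Fix $d,r,\delta$. Consider $\delta$-lc pairs $(U,B)$ of dimension $d$ with a contraction $h:U\to Z$ such that $-K_U$ is big over $Z$ and $K_U+B\sim_{\mathbb Q}h^*D$. Suppose that $A-D$ is ample for some very ample $A$ with $A^{\dim Z}\le r$. Then the varieties $U$ are bounded. So are the pairs $(U,B')$, where $0\le B'\le B$ has non-zero coefficients at least $1/2$. Here $Z$ may be a point, and $h$ may be birational.

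**(B3)** [B3, Theorem 1.1]. Let $(U,B)$ be $\delta$-lc of dimension $d$ and let $h:U\to Z$ be a contraction, with $-K_U$ big over $Z$ and $K_U+B\sim_{\mathbb Q}h^*D$. On every model of $Z$, the discriminant has coefficients at most $1-\delta_1$, where $\delta_1=\delta_1(d,\delta)>0$.

In (B3), the coefficient $b_P$ of the discriminant along $P$ is defined by requiring $1-b_P$ to be the log canonical threshold of the pull-back of $P$, over the generic point of $P$. The discriminant $B_Z$ on $Z$ is effective. On a high enough resolution $T$ of $Z$, the canonical bundle formula gives $D\sim_{\mathbb Q}K_T+B_T+M_T$, where $M_T$ is nef and is compatible with further pull-back.

In a sequence of polarized varieties $(V,A)$, with $A$ very ample and $A^d$ bounded, call a divisor *small* if its degree tends to $0$.

**Lemma 3.2.** *Suppose that, in such a sequence, $(V,B)$ is $\mathbb Q$-factorial and $\delta$-lc, and that $K_V+B$ is small.*

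1. *$\deg B$ is bounded.*
2. *If $G\ge0$ is small, then $(V,B+G)$ is eventually $\delta/2$-lc.*
3. *If $D$ is a small pseudo-effective $\mathbb Q$-divisor, there is a small $G\ge0$ with $D+G\sim_{\mathbb Q}\eta A$ and $\eta\to0$.*

*Proof.* Adjunction on a curve section bounds $\deg K_V$ from below, which gives (1). A prime divisor of degree $t$ lies on a hypersurface of degree $t$ that does not contain $V$. Hence $(\deg D)A-D$ is pseudo-effective whenever $D$ is. This gives (3). It also lets us apply (B1) with a bounded multiple of $A$, so that $(V,B+2G)$ is eventually lc. Then (2) follows by convexity. ∎

## 4. Pairs that are nearly Calabi–Yau

Say that a movable curve class $\alpha$ on a smooth variety $W$ is *steep* if $K_T\cdot g_*\alpha\le-1$ for every fibration $g:W\dashrightarrow T$ with $T$ smooth of positive dimension. In particular, $K_W\cdot\alpha\le-1$.

**Proposition 4.1.** *Fix $d\ge1$ and $0<\delta<1$. Consider a sequence of triples $(W,\Delta,\alpha)$, where $W$ is smooth of dimension $d$, $(W,\Delta)$ is $\delta$-lc, $\Delta$ is big, $K_W+\Delta$ is pseudo-effective and $\alpha$ is steep. Suppose that*
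$$(K_W+\Delta)\cdot\alpha\to0.$$
*Then, along a subsequence, there are birational contractions $W\dashrightarrow V$ onto $\mathbb Q$-factorial varieties, with very ample divisors of bounded degree, such that $K_V+\Delta_V$ is small and $(V,\Delta_V)$ is $\delta'$-lc for a fixed $\delta'>0$.*

*Proof.* We use induction on $d$ and pass to subsequences freely.

*Step 1: a fibration.* Let $s$ be least such that $K_W+s\Delta$ is pseudo-effective. Then $0<s\le1$ and
$$0\le(K_W+s\Delta)\cdot\alpha\le-(1-s)+s(K_W+\Delta)\cdot\alpha .$$
So $s\to1$ and $(K_W+s\Delta)\cdot\alpha\to0$. The divisor $K_W+s\Delta$ is not big, so by (M) it has an Iitaka fibration $W\dashrightarrow T$ with $\dim T<d$.

If $T$ is a point, then the minimal model of $(W,s\Delta)$ is bounded by (B2). Lemma 3.2 then finishes the proof, since $(1-s)\Delta$ is small on that model. So assume that $\dim T>0$.

Choose $T$ smooth and so high that no prime divisor of $W$ has image of codimension at least $2$ in $T$. This is possible because a divisorial valuation restricts to a trivial or divisorial one, and only finitely many divisors are at issue. It follows that
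$$\text{on every model over }T,\text{ the image of }\alpha\text{ has degree }0\text{ on each divisor exceptional over }T.\tag{4.1}$$
So the images of $\alpha$ on these models are the pull-backs of a single class $\beta$, and $\beta$ is steep.

Take a log resolution $p:W'\to W$ that maps to $T$. Let $\Delta'$ be the strict transform of $s\Delta$ plus all the exceptional divisors with coefficient $1-\delta/2$. Then $\Delta'$ is big and
$$K_{W'}+\Delta'=p^*(K_W+s\Delta)+E',\tag{4.2}$$
where $E'$ is exceptional and contains each exceptional divisor with coefficient at least $\delta/2$.

Let $(Y,\Delta'_Y)$ be a good minimal model of $(W',\Delta')$ over $T$. It has a contraction $Y\to Z$, with $Z\to T$ birational, such that $K_Y+\Delta'_Y$ is $\mathbb Q$-linearly equivalent to the pull-back of a pseudo-effective divisor $D$. Moreover
$$D\cdot\beta\le(K_{W'}+\Delta')\cdot\alpha=(K_W+s\Delta)\cdot\alpha\to0.$$

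*Step 2: the base.* Apply (B3) to $Y\to Z$ and take a high log resolution $T'\to Z$. Choose an ample $\mathbb Q$-divisor $J$ on $T'$ with $J\cdot\beta\to0$. Let $M'\sim_{\mathbb Q}M_{T'}+J$ be general and effective, with coefficients close to $0$. Let $\Theta$ be the sum of $M'$, the strict transform of $B_Z$, and the divisors exceptional over $Z$ with coefficient $1-\delta_1/2$.

Then $(T',\Theta)$ is $\delta_1/2$-lc, $\Theta$ is big, and
$$K_{T'}+\Theta\sim_{\mathbb Q}D+J+E'',$$
where $E''$ is exceptional over $Z$ and contains each such exceptional divisor with coefficient at least $\delta_1/2$. By (4.1), $(K_{T'}+\Theta)\cdot\beta\to0$.

The induction hypothesis gives a birational contraction $T'\dashrightarrow S$, with $(S,A)$ bounded and $K_S+\Theta_S$ small. So $D_S$ and $E''_S$ are small. Therefore $E''_S=0$ eventually, which means that $Z\dashrightarrow S$ is a birational contraction.

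By Lemma 3.2 there is $G\ge0$ on $S$, containing a general member of $|A|$ with coefficient $1/2$, such that
$$D_S+G\sim_{\mathbb Q}(\tfrac12+\eta)A,\qquad\eta\to0,$$
and $(S,\Theta_S+G)$ is $\delta_2$-lc for a fixed $\delta_2>0$.

*Step 3: singularities over $S$.* On any smooth model $T''$ dominating $T'$ and $S$, with map $\pi:T''\to S$, put $R=\pi^*(D_S+G)-D$. Define $\Theta^c$ by $K_{T''}+\Theta^c=\pi^*(K_S+\Theta_S+G)$. Then
$$\Theta^c-B_{T''}-R-M'\sim_{\mathbb Q}\pi^*J_S-J .$$
The left side is $\pi$-exceptional and its negative is $\pi$-nef. By the negativity lemma it is effective. Hence
$$b_P+R_P\le1-\delta_2\quad\text{for every divisor }P\text{ over }S.\tag{4.3}$$

Let $W''$ be a high resolution of $Y$ that maps to $T''$. Let $\Delta^\sharp$ be the crepant pull-back of $\Delta'_Y$ plus the pull-back of $R$; it may have negative coefficients. Then $K_{W''}+\Delta^\sharp$ is $\mathbb Q$-linearly equivalent to the pull-back of $D_S+G$.

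A horizontal divisor has log discrepancy at least $\delta/2$ for $(W'',\Delta^\sharp)$. The valuation of a vertical divisor restricts to $m\operatorname{ord}_P$ for some $P$ and some $m\ge1$. By the definition of $b_P$ and (4.3), its log discrepancy is at least
$$m(1-b_P)-mR_P\ge\delta_2 .$$
So all log discrepancies are at least $2\delta_3:=\min(\delta/2,\delta_2)$.

*Step 4: a model over $S$.* Let $\mathcal E$ be the set of divisors on $W''$ that are exceptional over $Y$ or have image of codimension at least $2$ in $S$. Let $\Delta''$ have coefficient $1-\delta_3$ along $\mathcal E$ and agree with $\Delta'_Y$ elsewhere. We may assume that it has simple normal crossings. It is big, and by Step 3
$$K_{W''}+\Delta''\sim_{\mathbb Q}(\text{pull-back of }D_S)+Q,$$
where $Q$ is effective with support $\mathcal E$.

Let $h:U\to S$ be a good minimal model of $(W'',\Delta'')$ over $S$. We claim that $Q_U=0$. Away from a set of codimension $2$, $S$ is an open subset of $Z$. Over this open set $Q$ is exceptional over $Y$, so it is contracted. Thus $Q_U$ lies over a set of codimension at least $2$. It is also semi-ample over $S$, so it is the pull-back of an effective, exceptional, relatively ample divisor on a birational model of $S$. By the negativity lemma it vanishes.

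Therefore $Y\dashrightarrow U$ is a birational contraction and $K_U+\Delta'_U\sim_{\mathbb Q}h^*D_S$. The pair $(U,\Delta'_U+h^*G)$ is crepant to $(W'',\Delta^\sharp)$, so it is $2\delta_3$-lc. By (B2), $U$ is bounded and $h^*A$ has bounded degree. Since $\eta A-D_S$ is pseudo-effective, $K_U+\Delta'_U$ is small.

By (4.2), $E'_U$ is then small, so it is eventually zero. That is, $W\dashrightarrow U$ is a birational contraction and $\Delta'_U=s\Delta_U$. By Lemma 3.2, $(1-s)\Delta_U$ is small and $(U,\Delta_U)$ is eventually $\delta_3$-lc. Take $V=U$. ∎

Let $M$ be a nef divisor on a smooth variety $W$, with $K_W+M$ pseudo-effective. Let $\mathcal A(M)$ be the set of prime divisors on $W$ that are not components of $N(K_W+M)$, regarded as a set of valuations. Put
$$\rho(M)=\rho(W)-\#\{\text{components of }N(K_W+M)\}\ge0.$$
Neither changes when $W$ is replaced by a higher smooth model, since each new divisor enters the negative part. If $M'-M$ is nef, then
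$$\mathcal A(M)\subset\mathcal A(M'),\qquad\#\bigl(\mathcal A(M')\setminus\mathcal A(M)\bigr)=\rho(M')-\rho(M).\tag{4.4}$$

**Corollary 4.2.** *There are $\eta,\kappa>0$ and an integer $N_0$, depending only on $d=\dim W$, with the following property. Suppose that $M$ is a big and semi-ample $\mathbb Q$-divisor, that $K_W+M$ is pseudo-effective, and that $(K_W+M)\cdot\alpha\le\eta$ for some steep $\alpha$. Then $\rho((1+\kappa)M)\le N_0$.*

*Proof.* Otherwise there is a sequence with $\eta\to0$, rational $\kappa\to0$ and $\rho((1+\kappa)M)\to\infty$. Choose $\Delta\sim_{\mathbb Q}M$ with $(W,\Delta)$ $\frac12$-lc, and take $W\dashrightarrow V$ as in Proposition 4.1. Put $B=(1+\kappa)\Delta$. By Lemma 3.2 there is $G\ge0$ such that $(V,B_V+G)$ is $\delta''$-lc for a fixed $\delta''>0$, and $K_V+B_V+G$ is $\mathbb Q$-linearly equivalent to a small multiple of $A$.

Let $E$ be a divisor on $W$ that is contracted on $V$. Comparing pull-backs on a common resolution gives
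$$\nu_E(K_W+B)\ge a(E;V,B_V)-a(E;W,B),$$
where $a$ denotes log discrepancy. So if $E\in\mathcal A((1+\kappa)M)$, then $a(E;V,B_V+G)\le1$.

By (M) we can extract exactly these divisors on a model $V^+\to V$. By (B2) the varieties $V^+$ are bounded, so their Picard numbers are bounded. But $\rho(V^+)\ge\rho((1+\kappa)M)$, a contradiction. ∎

## 5. Invariant sets of divisors

Let $F\subset L$ be finitely generated fields over $\mathbb C$, with $F$ algebraically closed in $L$ and $\operatorname{trdeg}(L/F)=e\ge1$. Let $\sigma$ be an automorphism of $L$ with $\sigma F=F$. Say that $\sigma$ is *primitive over $F$* if $F$ and $L$ are the only $\sigma$-stable intermediate fields that are algebraically closed in $L$.

Fix a very ample divisor $H$ on a smooth model of $L/F$. Each $\sigma^iH$ is a base-point-free divisor on a higher model.

**Proposition 5.1.** *Suppose that $\sigma$ is primitive over $F$ and that $\sigma^iH\cdot H^{e-1}$ grows subexponentially in $|i|$. Then there are a smooth model $W$ of $L/F$ and a pseudo-effective divisor $D$ on $W$ such that $\sigma$ preserves the set of prime divisors of $W$ that are not in $N(D)$.*

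*Proof.* Extend scalars, and $\sigma$, to $\overline F$, which is abstractly isomorphic to $\mathbb C$. The divisor $D$ that we construct will be defined over $F$. If $K$ is pseudo-effective then $\mathcal A(0)$ is invariant and we take $D=K$. So assume that it is not.

Fix a rational $q<1$, close to $1$ in terms of $e$, and put
$$M_R=\sum_{|i|\le R}q^{|i|}\sigma^iH .$$
Then
$$M_{R+1}-M_R\quad\text{and}\quad q^{-1}M_{R+1}-\sigma^{\pm1}M_R\quad\text{are nef.}\tag{5.1}$$
The degrees of the $M_R$ converge. By Siu's inequality, $CH-M_R$ is pseudo-effective for some $C$ independent of $R$, and so is $q^{-1}M_R-M_{R+e}$ for large $R$. Let $\tau_R$ be the pseudo-effective threshold of $K+tM_R$. It is rational and decreases to a limit $\tau>0$.

*Step 1: an extremal curve.* Choose a $\frac12$-lc boundary $\Delta\sim_{\mathbb Q}\tau_RM_R$ and pass to a good minimal model. A general fibre of its Iitaka fibration has positive dimension, and it is bounded by (B2).

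Let $\gamma$ be a general curve section of such a fibre in an embedding of bounded degree. It avoids any given subset of codimension $2$. So it defines an integral movable class on our smooth models, with
$$(K+\tau_RM_R)\cdot\gamma=0,\qquad0<-K\cdot\gamma\le c(e).$$
Let $L(\gamma)$ be the function field of the base. It consists of the functions that are constant on all these curves, and it is algebraically closed in $L\otimes\overline F$.

Let $g$ be any fibration onto a smooth $T$, and let $A_T$ be ample on $T$. Since $M_R$ is nef and big, on a suitable model we have $\tau_RM_R\sim_{\mathbb Q}\Theta+\epsilon g^*A_T$, with $\Theta$ a klt boundary and $\epsilon>0$. By (P), $K+\Theta-g^*K_T$ is pseudo-effective. Hence
$$g^*K_T\cdot\gamma\le-\epsilon\,g^*A_T\cdot\gamma .$$
The left side is an integer. Therefore
$$g^*K_T\cdot\gamma\le0,\quad\text{and}\quad g^*K_T\cdot\gamma\le-1\ \text{ unless }\ \overline F(T)\subset L(\gamma).\tag{5.2}$$

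*Step 2: a steep class.* Let $L_0$ be the intersection of the Galois conjugates of $L(\gamma)$, and put $L_{j+1}=L_j\cap\sigma L_j$. These fields are defined over $F$, are algebraically closed in $L\otimes\overline F$, and have transcendence degree less than $e$. If $L_{j+1}=L_j$ then $L_j$ is $\sigma$-stable, so it equals $\overline F$. Otherwise the transcendence degree drops. Hence $L_{e-1}=\overline F$.

So we can choose at most $e$ classes $\gamma_j$ whose fields $L(\gamma_j)$ meet in $\overline F$, each the image of a Galois conjugate of $\gamma$ under some $\sigma^i$ with $0\le i<e$. By (5.2) their sum $\alpha$ is steep. For large $R$,
$$M_R\cdot\gamma_j\le q^{-e}M_{R+e}\cdot\gamma\le q^{-e-1}M_R\cdot\gamma,$$
so that
$$(K+\tau_RM_R)\cdot\alpha\le e\,c(e)\,(q^{-e-1}-1).$$

*Step 3: invariance.* Take $\eta,\kappa,N_0$ from Corollary 4.2. We choose $q$ so that the last bound is at most $\eta$ and $q^{-N_0-2}\le1+\kappa$.

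Let $\tau<t\le(1+\kappa)\tau$. For large $R$ we have $0\le\rho(tM_R)\le N_0$. By (4.4) the sets $\mathcal A(tM_R)$ are eventually independent of $R$; call their limit $\mathcal A_t$. By (5.1),
$$\sigma^{\pm1}\mathcal A_t\subset\mathcal A_{t/q}$$
whenever both sets are defined.

The $N_0+2$ sets $\mathcal A_t$ with $t=\tau q^{-j}$ and $1\le j\le N_0+2$ form an increasing chain. By (4.4), two consecutive ones coincide, and their common value is $\sigma$-invariant. Take $D=K+tM_R$ for the corresponding $t$ and large $R$. ∎

## 6. Lattices and buildings

Say that a sequence *grows linearly* if it is at least $cn$ for some $c>0$ and all large $n$.

**Lemma 6.1.** *Let $\sigma$ be an automorphism of a finitely generated abelian group, and suppose that $\|\sigma^nv\|$ is subexponential for $n\ge0$. Then either $v$ has finite orbit or $\|\sigma^nv\|$ grows linearly.*

*Proof.* The eigenvalues of $\sigma$ on the rational span of the orbit are roots of unity, by Kronecker's theorem. So, modulo torsion, $\sigma^nv$ is polynomial in $n$ on each residue class to a suitable modulus. These polynomials all have the same degree. ∎

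Now let $f\in\operatorname{Bir}(X)$, and put $L=\mathbb C(X)$ and $\sigma=f^*$. Let $F$ be the set of $\varphi\in L$ for which $\deg\sigma^n\varphi$ is bounded for $n\ge0$. It is a $\sigma$-stable field. It is algebraically closed in $L$, since the poles of a root of a monic polynomial are bounded by those of its coefficients. By Weil's theorem, $F=\mathbb C(Y)$ for a smooth model $Y$ on which $\sigma$ acts as an automorphism with a power in $\operatorname{Aut}^0(Y)$.

**Lemma 6.2.** *Let $u\in L^*$, and suppose that $\Phi=u\sigma$ preserves an $F$-subspace $V\subset L$ of finite dimension $r\ge2$. Then $\deg f^n$ grows linearly.*

*Proof.* Take a basis $w_1,\dots,w_r$ of $V$ and write $\Phi^nw_i=\sum_ka_{ik}w_k$. Let $A_n$ be the matrix $(a_{ik})$, and let
$$h(A_n)=-\sum_P\deg P\cdot\min_{i,k}\operatorname{ord}_P(a_{ik})$$
be its projective height, where $P$ runs over the prime divisors of $Y$. This height is unbounded. Otherwise $\sigma^n(w_2/w_1)=\Phi^nw_2/\Phi^nw_1$ would have bounded degree, and $w_2/w_1$ would lie in $F$.

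We first show that $h(A_n)\le C\deg f^n$. Put $\varphi_i=\sigma^n(w_i/w_1)$. The matrix $A_n$ solves the linear equations
$$\sum_kx_{ik}w_k-\sum_kx_{1k}\varphi_iw_k=0\qquad(2\le i\le r).$$
Up to a scalar it is the only solution over $F$. Indeed, for any solution the element $(\sum x_{1k}w_k)/\Phi^nw_1$ multiplies $V$ into itself, so it is algebraic over $F$ and lies in $F$.

Fix a commuting basis of $\operatorname{Der}(L/F)$, and adjoin the equations obtained by differentiating the coefficients $w_k$ and $\varphi_iw_k$ up to order $2r$. By the Wronskian criterion, the solutions of the enlarged system over $L$ form the line spanned by $A_n$. Its coefficients have degree $O(\deg f^n)$, so Cramer's rule gives the claim.

It remains to show that $h(A_n)$ grows linearly. We have
$$r\,h(A_n)=\sum_P\deg P\cdot\delta_P(A_n),\qquad\delta_P(A)=\operatorname{ord}_P\det A-r\min\operatorname{ord}_P(a_{ik})\ge0.$$
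Only finitely many $\sigma$-orbits of divisors contribute, and $\deg P$ is bounded on each.

Fix one orbit $P_j=\sigma^jP$, and let $\mathcal B$ be the Bruhat–Tits building of $PGL(V)$ at $P$. Let $\Lambda_j\in\mathcal B$ be the class of the lattice $\Phi^{-j}\bigl(\bigoplus_i\mathcal O_{P_j}w_i\bigr)$. By the theory of elementary divisors,
$$\delta_{P_{j+n}}(A_n)\asymp\operatorname{dist}(\Lambda_j,\Lambda_{j+n}).$$

If the orbit is infinite, then $\Lambda_j=\Lambda_{j+1}$ for all but finitely many $j$. Its contribution is bounded if $\Lambda_{-\infty}=\Lambda_{+\infty}$, and grows linearly otherwise.

If the orbit has period $m$, then $\Phi^m$ is a simplicial isometry of $\mathcal B$. Such an isometry has a fixed point or an axis [Br]. So again the contribution is bounded or grows linearly.

Since the sum is unbounded, some contribution grows linearly. ∎

**Theorem 6.3.** *If $\deg f^n$ is unbounded, then there is $c>0$ with $\deg f^n\ge cn$ for every $n\ge1$.*

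*Proof.* By submultiplicativity, either $\deg f^n\ge c\lambda^n$ for some $\lambda>1$ and all $n$, or the degrees are subexponential in both directions. Assume the latter.

We have $F\ne L$. Replace $L$ by a $\sigma$-stable subfield that strictly contains $F$, is algebraically closed in $L$, and has least transcendence degree. Up to a constant this does not increase degrees, and now $\sigma$ is primitive over $F$.

Take $W$ and $D$ from Proposition 5.1. Let $B_j$ be the components of $N(D)$ over $F$, and let $\mathcal A$ be the invariant set of the remaining prime divisors. Choose the smooth model $X$ so that it maps to $Y$ with generic fibre $W$, and let $H$ be very ample on $X$.

The map $f$ induces an automorphism of the Albanese image $Z$ of $X$. Apply Lemma 6.1 to an ample class on $Z$. Either we are done, or $\mathbb C(Z)\subset F$. In the second case $\operatorname{Pic}^0(X)$ restricts trivially to $W$, so that
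$$\operatorname{Cl}=\operatorname{Pic}(W)/\langle B_j\rangle$$
is a quotient of $\operatorname{NS}(X)$.

The group $\operatorname{Cl}$ is the group of divisors supported on $\mathcal A$ modulo principal ones, so $\sigma$ acts on it. The class $\sigma^n[H]$ is the image of the effective divisor $f^{n*}H$, so it has norm $O(\deg f^n)$. By Lemma 6.1 again, we are done unless $[H]$ is periodic. Replacing $f$ by a power, we may assume that $[H]$ is fixed.

Then $\sigma H=H+\operatorname{div}u$ along $\mathcal A$, for some $u\in L^*$. Put $\Phi=u\sigma$ and $V_0=H^0(W,H)$. For each $n\in\mathbb Z$, the space $\Phi^nV_0$ defines a linear system without fixed component in
$$\Bigl|H+\sum_ja_j(n)B_j\Bigr|$$
for some integers $a_j(n)$. These integers are bounded, since otherwise a normalized limit would contradict Lemma 3.1. So $V=\sum_n\Phi^nV_0$ is finite-dimensional over $F$, and Lemma 6.2 applies. ∎

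## 7. Heights and distortion

We return to a finitely generated group $\Gamma$ and an element $f\in\Gamma$ of infinite order. The next result extends the height argument of [CC1] to arbitrary algebraic subgroups.

**Proposition 7.1.** *Theorem 1.1 holds if $\deg f^n$ is bounded.*

*Proof.* Since $|f^{mn}|\le m|f^n|$, we may replace $f$ by a power. By Weil's theorem we may then assume that $f$ generates a dense subgroup of a connected commutative group $G\subset\operatorname{Aut}^0(X)$. Let $G'$ be the quotient of $G$ by its unipotent radical; it is semi-abelian. If the image of $f$ in $G'$ is torsion, then $G\cong\mathbb G_a$. Replacing $X$ by a Cartesian power, we may assume that $G$ has finite stabilizers on a dense open set $X^\circ$.

All these data, together with the generators of $\Gamma$ and their inverses, spread out over a finitely generated smooth domain $R$. We specialize to $\overline{\mathbb Q}$, keeping the image of $f$ in $G'$, or in $\mathbb G_a$, of infinite order. To see that this is possible, embed $R$ in the integers of a $p$-adic field. The $p$-adic logarithm of that image is non-zero, and it remains so at nearby algebraic points of $\operatorname{Spec}R$. Specialization does not increase word length.

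Let $h\ge1$ denote logarithmic Weil heights on $X$ and on $G$. If $G=\mathbb G_a$, then $h(f^n)\ge c\log n$. Otherwise $h(f^n)\ge cn$: either $f$ has infinite order in the abelian quotient of $G'$, or a power of $f$ gives a non-torsion point of its torus. So it is enough to prove that $h(f^n)\le C^r$, where $r=|f^n|$.

Write $f^n=s_r\cdots s_1$ in the generators. Fix a hypersurface $Z_0\supset X\setminus X^\circ$ outside which each generator is an open immersion. The points $x$ for which one of $x,\ s_1x,\ s_2s_1x,\dots$ falls in $Z_0$ lie on a hypersurface of degree at most $C^r$. Project $X$ finitely onto a projective space. The image of this hypersurface misses a point with integer coordinates of size at most $C^r$. So there is a point $x$ off the hypersurface with $h(x)=O(r)$.

Each generator multiplies heights outside $Z_0$ by at most a constant, so $h(f^nx)\le C^r$. The morphism
$$G\times X^\circ\to X\times X,\qquad(g,x)\mapsto(x,gx)$$
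is quasi-finite. By noetherian induction, heights on its source are bounded by a constant multiple of the heights of their images. Hence $h(f^n)\le C^r$, after enlarging $C$. ∎

**Theorem 7.2.** *There is $c>0$ such that $|f^n|\ge c\log\log n$ for all $n\ge3$. If no positive power of $f$ lies in a subgroup $\mathbb G_a$, then $|f^n|\ge c\log n$.*

*Proof.* If the degrees are bounded, this is Proposition 7.1. Otherwise Theorem 6.3 gives $cn\le\deg f^n\le C^{|f^n|}$. ∎

**Corollary 7.3.**

1. *If $a_0,\dots,a_3\in\operatorname{Bir}(X)$ satisfy $a_{i+1}a_ia_{i+1}^{-1}=a_i^2$ for $i=0,1,2$, then $a_0$ has finite order.*
2. *Every image of Higman's group in $\operatorname{Bir}(X)$ is trivial.*
3. *Every image of the Baumslag–Gersten group in $\operatorname{Bir}(X)$ is cyclic.*

*Proof.* (1) For $n=2^{2^{2^r}}$ the relations express $a_0^n$ as a word of length $O(r)$. If $a_0$ had infinite order, this would contradict Theorem 7.2.

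(2) By (1), the image of each $a_i$ has finite order $n_i$, and $n_i$ divides $2^{n_{i+1}}-1$. Suppose that the $n_i$ are not all $1$, and let $p$ be the least prime that divides one of them, say $n_i$. The order of $2$ modulo $p$ is greater than $1$ and divides both $p-1$ and $n_{i+1}$. This contradicts the choice of $p$.

(3) Apply (1) to the elements $t^iat^{-i}$. The image of $a$ has finite order $m$, and $m$ divides $2^m-1$. The argument of (2) gives $m=1$. ∎
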